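\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Homeo}{\mathrm{Homeo}_0}
\newcommand{\diam}{\mathrm{diam}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\tf}{\tilde f}

\begin{document}

\title{Non-spreading homeomorphisms of closed surfaces:\\ conjugacy classes and distortion}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $f$ be a homeomorphism of a compact connected surface $S$, isotopic to the identity. It is non-spreading if, in the universal cover, the diameter of the iterates of a fundamental domain grows sublinearly. We prove that, when $S$ is neither the sphere nor the projective plane, this happens exactly when the closure of the conjugacy class of $f$ contains an isometry. For the torus and for closed surfaces of higher genus, this was conjectured by Militon. It follows that, on every compact surface except the projective plane, the distortion elements of $\Homeo(S)$ are the non-spreading homeomorphisms. The method applies to arbitrary homeomorphisms. For instance, if the rotation set of a torus homeomorphism lies inside a triangle, then some conjugate has all its displacements in this triangle. The same statement for parallelograms is false.
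\end{abstract}

\section{Conjugates of non-spreading homeomorphisms}

A circle homeomorphism with rotation number $\alpha$ need not be conjugate to the rotation of angle $\alpha$, but its conjugates always accumulate on this rotation. Thus a change of coordinates can make a single iterate behave almost like the asymptotic average. This article deals with the same phenomenon on surfaces.

Surfaces are compact and connected, and may be non-orientable. We write $\Homeo(S)$ for the group of homeomorphisms of $S$ isotopic to the identity, with the uniform topology. Conjugacy always takes place in this group. We give $S$ a standard metric of constant curvature, and we call \emph{rotation} any element of the identity component of its isometry group. The rotations of the torus are its translations, and the identity is the only rotation when $\chi(S)<0$.

Let $(X,d)$ be the universal cover of $S$ and $\Gamma$ its deck group. For $f\in\Homeo(S)$, we denote by $\tf$ a lift obtained by lifting an isotopy from the identity. It commutes with $\Gamma$.

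\begin{definition}[\cite{M2}]
The homeomorphism $f$ is \emph{non-spreading} if $\diam(\tf^n(D))/n\to0$ for one, hence any, compact fundamental domain $D\subset X$.
\end{definition}

On $\T^2$, the \emph{rotation set} $\rho(\tf)$ of Misiurewicz and Ziemian \cite{MZ} is the set of limits of sequences $(\tf^{n_j}(y_j)-y_j)/n_j$ with $n_j\to\infty$. A torus homeomorphism is non-spreading exactly when it is a \emph{pseudo-rotation}, that is, when $\rho(\tf)$ is one point. The first result on our problem is a consequence of the dynamical tilings built in \cite{Kw} (see \cite[Theorem 1.3]{M2}).

\begin{theorem}[Kwapisz]
Let $f$ be a $C^1$ diffeomorphism of $\T^2$ with $\rho(\tf)=\{(\alpha_1,\alpha_2)\}$, where $1,\alpha_1,\alpha_2$ are rationally independent. Then the translation by $(\alpha_1,\alpha_2)$ is a limit of conjugates of $f$.
\end{theorem}

B\'eguin, Crovisier, Le Roux and Patou \cite{BCLP} obtained the analogue for irrational pseudo-rotations of the closed annulus. Militon extended it as follows \cite[Theorems 1.5, 1.6 and 1.11]{M2}.

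\begin{theorem}[Militon]\label{boundary}
Suppose that $\partial S\neq\emptyset$ and that $S$ is not the M\"obius strip. Then the closure of the conjugacy class of a non-spreading element of $\Homeo(S)$ contains a rotation.
\end{theorem}

His proofs rely on the boundary. He conjectured the same conclusion for the torus and for closed surfaces of genus at least two \cite[Conjecture 1.14]{M2}. (A coarser relation, weak conjugacy, has since been studied in \cite{LPSW}.) We prove this conjecture, together with its non-orientable counterpart.

\begin{theorem}\label{main}
Let $S$ be a compact surface other than the sphere and the projective plane, and let $f\in\Homeo(S)$ be non-spreading. Then the closure of the conjugacy class of $f$ contains a rotation. This rotation is the translation by $\alpha$ if $S=\T^2$ and $\rho(\tf)=\{\alpha\}$, and it is the identity if $\chi(S)<0$.
\end{theorem}

For the torus and for closed hyperbolic surfaces, we obtain it from statements which hold for every homeomorphism. The \emph{displacements} of a map $g$ of $\R^2$ are the vectors $g(y)-y$.

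\begin{theorem}\label{triangle}
Let $f\in\Homeo(\T^2)$ and let $\Delta$ be a triangle whose interior contains $\rho(\tf)$. There exists $h\in\Homeo(\T^2)$ such that all the displacements of $\tilde h\tf\tilde h^{-1}$ belong to $\Delta$.
\end{theorem}

One might expect this to hold for any convex neighbourhood of the rotation set. It does not: for parallelograms one loses exactly a factor $2$.

\begin{proposition}\label{sharp}
Consider the following assertion: for every $f\in\Homeo(\T^2)$ and every parallelogram $\mathcal R\supset\rho(\tf)$, some conjugate $\tilde h\tf\tilde h^{-1}$ has all its displacements in a translate of $c\mathcal R$. It is true for $c>2$ and false for $0<c<2$.
\end{proposition}

On a closed hyperbolic surface, set $|f|=\sup_{y\in X}d(\tf(y),y)$ and $s(f)=\lim_n|f^n|/n$.

\begin{theorem}\label{hyperbolic}
For every closed hyperbolic surface $S$ there is a constant $C$ such that, for all $f\in\Homeo(S)$,
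$$s(f)\leq\inf_{h\in\Homeo(S)}|hfh^{-1}|\leq C\,s(f).$$
\end{theorem}

Averaging the iterates of $\tf$ gives a map which almost semi-conjugates $f$ to a rotation, and the difficulty is to make it injective. We use this map to build three families of cross sections of the suspension flow of $f$. We then simplify their intersections, keeping them transverse to the flow, until they look like three families of parallel planes. The use of triangles and of cross sections (in the sense of \cite{Fr}) to produce tilings is borrowed from Kwapisz \cite{Kw}. The cut-and-paste arguments are in the tradition of Waldhausen \cite{Wa} and of Hass and Scott \cite{HS}. What we add is a simplification procedure which needs neither smoothness nor arithmetic conditions, and which keeps track of the fundamental group on surfaces of any genus.

\section{Distortion elements of $\Homeo(S)$}

\begin{definition}
An element $f$ of a group is \emph{distorted} if it lies in a finitely generated subgroup in which the word length of $f^n$ is $o(n)$.
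\end{definition}

Distorted elements of $\Homeo(S)$ are non-spreading (\cite{FH}, \cite[Proposition 2.2]{M2}). The converse was known for the sphere, where every element is distorted \cite{CF}, and for the surfaces of Theorem \ref{boundary} \cite{M2}. On the other orientable surfaces, it was known in the situation of Kwapisz's theorem, and under the assumption $d_n\log d_n=o(n)$, where $d_n=\diam(\tf^n(D))$ \cite{M1}.

\begin{corollary}\label{distortion}
Let $S$ be a compact surface other than the projective plane. An element of $\Homeo(S)$ is distorted if and only if it is non-spreading. If moreover $S$ is not the sphere, this holds if and only if the closure of its conjugacy class contains a rotation.
\end{corollary}

\begin{proof}
In view of Theorem \ref{main} and of the results just recalled, we only have to show that $f$ is distorted when its conjugates accumulate on a rotation. A rotation has arbitrarily large powers arbitrarily close to the identity. By Lemma \ref{frag} below, these powers are products of a bounded number of homeomorphisms, each supported in a member of a fixed finite cover by discs and half-discs. Such an element is distorted \cite[Proposition 3.4]{M2}. Finally, a homeomorphism whose conjugates accumulate on a distorted element is distorted \cite[Theorem 2.5]{M2}.
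\end{proof}

\begin{remark}
The projective plane has to be excluded from Corollary \ref{distortion}, hence from Theorem \ref{main}. All its homeomorphisms are non-spreading. But B\"oke \cite[Theorem 1.1]{Bo} constructed non-zero homogeneous quasi-morphisms on $\Homeo(\R\mathrm P^2)$, and these vanish on distorted elements. We do not decide whether Theorem \ref{main} holds for the sphere.
\end{remark}

\section{Flat models}

In this section $S$ is closed and flat or hyperbolic. Let $\Pi\subset\R^3$ be the Euclidean plane of vectors whose coordinates add up to $0$.

\begin{definition}
A \emph{model} consists of an isometry $A$ of $X$ commuting with $\Gamma$ and a continuous map $x=(x_1,x_2,x_3):X\to\Pi$ with the following properties.
\begin{itemize}
\item[(M1)] Each element of $\Gamma$ permutes the functions $x_i$ up to adding rational constants. The functions $x_i\circ A-x_i$ are rational constants.
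\item[(M2)] The map $x$ is a local diffeomorphism outside a closed discrete set of \emph{cone points}. At a cone point it is a two-fold branched cover, and the numbers $x_i-x_j$, $i\neq j$, are irrational.
\item[(M3)] The length metric $d_x$ pulled back from $\Pi$ is bi-Lipschitz equivalent to $d$.
\end{itemize}
\end{definition}

\begin{definition}\label{slow}
The lift $\tf$ is \emph{slow} for the model if there are a continuous map $F:X\to X$ commuting with $\Gamma$, and an open, fibrewise convex set $V\subset TX$ invariant under $\Gamma$ and $A$, such that:
\begin{enumerate}
\item along every $C^1$ path $c$ with velocity in $V$, the three functions $x_i(c(t))+t$ are strictly increasing;
\item for every $y$, the geodesic $t\in[0,1]\mapsto F_t(y)$ from $F(y)$ to $A^{-1}F\tf(y)$ has its velocity in $V$.
\end{enumerate}
\end{definition}

\begin{proposition}\label{key}
There is a universal constant $C_0$ with the following property. Suppose that $\tf$ is slow for a model $(x,A)$. Then, for arbitrarily large integers $k$, there is a homeomorphism $H$ of $X$ commuting with $\Gamma$ such that $g=A^{-1}H\tf H^{-1}$ satisfies, for all $y$ and $i$,
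$$x_i(g(y))-x_i(y)\geq-1-\frac2k\qquad\text{and}\qquad d_x(g(y),y)\leq C_0.$$
\end{proposition}

Such an $H$ lifts a homeomorphism of $S$ homotopic to the identity, which belongs to $\Homeo(S)$ by \cite{Ep}. We first deduce our theorems from the proposition, and prove it in Section \ref{sectkey}.

\section{Conjugacy classes: the torus and the Klein bottle}

\begin{proof}[Proof of Theorem \ref{triangle}]
Choose a triangle $\Delta'\subset\operatorname{int}\Delta$ with rational vertices whose interior contains $\rho(\tf)$, and let $\beta$ be its barycentre. Then $\Delta'-\beta=\{x_1,x_2,x_3\geq-1\}$ for three rational linear forms $x_i$ with sum zero. Together with the translation $A$ by $\beta$, they form a model. Put $V=\operatorname{int}(\Delta'-\beta)$ and $F=\frac1n\sum_{j=0}^{n-1}\tf^j$. For large $n$, the vector
$$A^{-1}F\tf(y)-F(y)=\frac{\tf^n(y)-y}{n}-\beta$$
belongs to $V$ for all $y$, so $\tf$ is slow. Proposition \ref{key} gives a conjugate with displacements in $\beta+(1+2/k)(\Delta'-\beta)$. This triangle lies in $\Delta$ for large $k$.
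\end{proof}

Taking small triangles proves Theorem \ref{main} for the torus.

\begin{proof}[Proof of Theorem \ref{main} for the Klein bottle]
Here $\Gamma$ is generated by $(u,v)\mapsto(u+1,-v)$ and $(u,v)\mapsto(u,v+1)$. The map $\tf$ lifts a pseudo-rotation of the orientation cover. As $\tf$ commutes with $\Gamma$, its rotation vector has the form $(\alpha,0)$. Take rational numbers $\sigma>0$ and $\beta$ with $|\alpha-\beta|<\sigma/2$. Let $A$ be the translation by $(\beta,0)$, let $x=(u+v,u-v,-2u)/\sigma$, and let $V$ consist of the vectors of length less than $\sigma/2$. The same average $F$ shows that $\tf$ is slow. Since $d\leq\sigma d_x$, some conjugate of $\tf$ is $C_0\sigma$-close to $A$. Now let $\sigma\to0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{sharp}]
If $c>2$, then $\mathcal R$ lies in the interior of a triangle contained in a translate of $c\mathcal R$, and Theorem \ref{triangle} applies.

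Let $c<2$ and choose $r\in(1/4,1/2)$ with $8rc<4$. After a linear change of coordinates we may work on $\R^2/\Lambda$, where $\Lambda=\Z\times N\Z$ and $N$ is a large multiple of $4$. We use the supremum norm. Let $a:\R/\Z\to\partial[-r,r]^2$ go once round this square at speed $8r$, starting at a corner, and let $b=(\frac12,\frac12)-a$. The loop $b-a$ avoids $\Z^2$ and winds once around each point of $\{0,1\}^2$. Let $T$ be the translation by $(0,1)$ and put
$$p_j=T^ja(j/N),\qquad q_j=T^jb(j/N)\qquad(j\in\Z).$$
The segments $[p_j,T^{-1}p_{j+1}]$ and $[q_j,T^{-1}q_{j+1}]$ are horizontal or vertical, of length $8r/N$. They and their translates by $\Z\times\{0\}$ are pairwise disjoint. Choose a homeomorphism $\varphi$ commuting with $\Lambda$ and supported in tiny disjoint neighbourhoods of these segments. We ask that it move the points near each segment in the direction of this segment by at most $8r/N$, and send its origin to its end. Then $\tf=T\varphi$ maps $p_j$ to $p_{j+1}$ and $q_j$ to $q_{j+1}$.

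Every orbit climbs at speed $1+O(1/N)$. In each vertical period, the segments pointing in a given direction lie in two bands of height $N/4+O(1)$. Hence $\rho(\tf)$ lies in a square $\mathcal R$ centred at $(0,1)$, of side $(8r+o(1))/N$.

For a homeomorphism $g$ commuting with $\Lambda$ and for $p\neq q$, let $\omega_g(p,q)$ be the continuous determination of the angle from $q-p$ to $g(q)-g(p)$ which tends to $0$ as $\|q-p\|\to\infty$. It satisfies $\omega_{g'g}(p,q)=\omega_g(p,q)+\omega_{g'}(g(p),g(q))$. Its value at a pair of fixed points is therefore invariant under conjugacy. If the displacements of $g$ lie in a square of side $\eta<\|q-p\|$, then $\omega_g(p,q)$ is the angle swept by the segment from $q-p$ to $g(q)-g(p)$. It follows that, for $m=(m_1,m_2)\in\{0,1\}^2$,
\begin{equation}\label{link}
\omega_{T^{-N}\tf^N}\bigl(p_0,\;q_{-m_2}-(m_1,0)\bigr)=\pm2\pi.
\end{equation}

Suppose that $g=\tilde h\tf\tilde h^{-1}$ has its displacements in a translate of $c\mathcal R$, and denote the side of this square by $w/N$. The square contains $(0,1)$, which is an average of displacements. The points $z_j=\tilde h(q_j)-\tilde h(p_j)$, $0\leq j\leq N$, form a closed polygon of length at most $w$. Along the $g$-orbit of the image under $\tilde h$ of the pair in \eqref{link}, the difference of the two points is $z_j-m+O(1/N)$. By \eqref{link}, each $m\in\{0,1\}^2$ must then be within $O(1/N)$ of the convex hull of the $z_j$. So both $u+v$ and $u-v$ have total variation at least $4-O(1/N)$ along the polygon. As $\|(u,v)\|=(|u+v|+|u-v|)/2$, we get $w\geq4-O(1/N)$. For large $N$ this contradicts $w=8rc+o(1)$.
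\end{proof}

\section{Conjugacy classes: closed hyperbolic surfaces}

\begin{lemma}
Every closed hyperbolic surface has a model $(\xi,\mathrm{id})$.
\end{lemma}

\begin{proof}
Start from the torus $\Pi/(\Pi\cap\Z^3)$. If $S$ is orientable, take a double cover branched over $|\chi(S)|$ generic points. Otherwise, cut $|\chi(S)|$ short disjoint slits $\{x_3=w,\ |x_1-x_2|\leq\theta\}$ with generic $w$ and $\theta$, and glue the two lips of each slit by exchanging $x_1$ and $x_2$. Each slit adds a cross-cap, and its two ends become one point of angle $4\pi$.

In both cases we get a flat cone surface homeomorphic to $S$. Halving the angles gives smooth charts at the cone points, in which the flat metric is bi-Lipschitz equivalent to a smooth one. Identify this surface with $S$ by a diffeomorphism, and let $\xi$ be the developing map.
\end{proof}

\begin{proof}[Proof of Theorem \ref{hyperbolic}]
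The first inequality holds because $s$ is a conjugacy invariant and $s(f)\leq|f|$. For the second, let $L$ be a bi-Lipschitz constant between $d$ and $d_\xi$, and let $\sigma>Ls(f)$ be rational. Use the model $x=\xi/\sigma$, $A=\mathrm{id}$, and let $V$ consist of the vectors of length less than $\sigma/L$.

Let $F(y)$ be the barycentre of $y,\tf(y),\dots,\tf^{n-1}(y)$ in the hyperbolic plane. The barycentre commutes with isometries and is $1$-Lipschitz for the $L^1$ Wasserstein distance \cite[Theorem 6.3]{St}. Hence $d(F\tf(y),F(y))\leq|f^n|/n<\sigma/L$ for large $n$, and $\tf$ is slow. Proposition \ref{key} gives $h$ with $|hfh^{-1}|\leq C_0L\sigma$. We may thus take $C=C_0L^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} for closed hyperbolic surfaces]
The map $\tf$ has a fixed point in $D$. Otherwise the geodesics from $y$ to $\tf(y)$ would define a nowhere vanishing vector field on $S$. So $|f^n|\leq\diam(\tf^n(D))+\diam(D)$. If $f$ is non-spreading, then $s(f)=0$ and Theorem \ref{hyperbolic} applies.
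\end{proof}

\section{Conjugacy classes: the M\"obius strip}

By Theorem \ref{boundary}, this is the last case of Theorem \ref{main}. We follow the plan used for the annulus in \cite{M2}: first find arcs across the strip, then work near the boundary.

\begin{proof}[Proof of Theorem \ref{main} for the M\"obius strip]
Here $X=\R\times[0,1]$ has coordinates $(u,v)$, and $\Gamma$ is generated by $\gamma(u,v)=(u+1,1-v)$. As $f$ is non-spreading, $(u\circ\tf^n-u)/n$ converges uniformly to the translation number $\alpha$ of $\tf$ on the boundary. Fix $\epsilon>0$ and an integer $k>1/\epsilon$. For large $n$, the function $w=\frac1n\sum_{j=0}^{n-1}u\circ\tf^j$ satisfies
$$w\circ\gamma=w+1,\qquad|w\circ\tf-w-\alpha|<\epsilon.$$
Perturb $w$, keeping these properties, so that it is smooth and the numbers $j/k$ are regular values of $w$ and of $w|_{\partial X}$.

Let $\Omega_j$ be the component of $\{w<j/k\}$ containing the left end of $X$. Let $c_j$ be the leftmost arc of $\{w=j/k\}$ joining the two boundary lines. Then $\Omega_j$ lies on the left of $c_j$, $c_j\subset\overline\Omega_j\subset\Omega_{j+1}$, and $\gamma(c_j)=c_{j+k}$. By connectedness, $\tf(\overline\Omega_j)\subset\Omega_{j'}$ if $j'\geq j+k(\alpha+\epsilon)$, and $\tf^{-1}(\overline\Omega_{j''})\subset\Omega_j$ if $j''\leq j+k(\alpha-\epsilon)$. Thus $\tf(c_j)$ lies between $c_{j''}$ and $c_{j'}$. Conjugate by a homeomorphism commuting with $\gamma$ and sending each $c_j$ to $\{u=j/k\}$. The resulting map $g$ satisfies $|u\circ g-u-\alpha|<3\epsilon$.

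Next choose, by descending induction, $0<v_1<\dots<v_k<1/2$ such that $g^{\pm1}(\{v\leq v_i\})\subset\{v<v_{i+1}\}$ for $i<k$. Let $\kappa$ be an increasing homeomorphism of $[0,1]$ with $\kappa(1-v)=1-\kappa(v)$ and $\kappa(v_i)=i/(2k+2)$. Conjugating by $(u,v)\mapsto(u,\kappa(v))$ keeps the horizontal estimate and makes the vertical displacement smaller than $2\epsilon$. Both conjugacies lift elements of $\Homeo(S)$ \cite{Ep}.
\end{proof}

\section{Arrangements of cross sections}\label{sectkey}

We now prove Proposition \ref{key}. Let $G=\Gamma\times\Z$ and let $\zeta$ generate the second factor. For a homeomorphism $g$ of $X$ commuting with $\Gamma$, let $E_g$ be the space $X\times\R$, on which $\Gamma$ acts through the first factor and
$$\zeta(y,t)=(g^{-1}(y),t+1).$$
This action of $G$ is free, proper and cocompact. It permutes the oriented vertical lines, which are the orbits of the suspension flow. As $G$ is torsion-free, no non-trivial element preserves a non-empty compact set. We write $\pr$ for the projection to $X$, and $E=E_{\tf}$.

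\subsection{The model arrangement}

Let $k$ be a large multiple of a common denominator of the constants in (M1), and define $h_i(y,t)=k(x_i(y)+t)$ on $E_A$. The surfaces $\{h_i=a\}$, $a\in\Z$, are the \emph{model sheets} of \emph{colour} $i$. They are graphs over $X$, and $G$ permutes them, possibly permuting the colours. A \emph{line} is a component of the intersection of two model sheets of different colours. A \emph{vertex} is a point on three model sheets.

All the cone angles of $(X,d_x)$ equal $4\pi$, so this space is CAT(0). We use three facts, in which distances are measured after projection to $(X,d_x)$.
\begin{itemize}
\item[(F1)] A line projects onto a complete geodesic avoiding the cone points. It meets each model sheet of the third colour exactly once. Its stabiliser is infinite cyclic and translates it.
\item[(F2)] Two distinct lines of a model sheet which meet cross once and then diverge. Two distinct lines lying in the same two model sheets are not at bounded distance from each other.
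\item[(F3)] The lines cut each model sheet into compact polygonal discs, so they form a connected graph in it. The components of the complement of all the model sheets have diameter at most $C_1/k$, with $C_1$ universal.
\end{itemize}
Indeed, a line projects onto a component of a level set $x_i-x_j\in\frac1k\Z$, which avoids the cone points by (M2). This gives (F1), the assertion on stabilisers coming from cocompactness. The first half of (F2) holds for transverse geodesics in a CAT(0) surface. For the second half, two geodesics at bounded distance bound a flat strip \cite[II.2.13]{BH}, and $x_i-x_j$ takes different values on its two sides. Finally, for small $r$, a component of the preimage under $x$ of a disc of radius $r$ is a copy of this disc, or a double cover branched at one point. This gives (F3) for large $k$.

\subsection{Existence of arrangements}

\begin{definition}
An \emph{arrangement} assigns to each model sheet $P^0$ a \emph{sheet} $P\subset E$ of the same colour, which is the graph of a continuous function $\tau_P:X\to\R$. We require the following.
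\begin{itemize}
\item[(A1)] The assignment is $G$-equivariant and the family of sheets is locally finite. Sheets of one colour are disjoint and in the same vertical order as in the model.
\item[(A2)] For $P,Q$ of different colours, $Z(P,Q)=\{\tau_P=\tau_Q\}$ is a topological $1$-submanifold of $X$ across which $\tau_P-\tau_Q$ changes sign. Where three sheets meet, the three corresponding curves are distinct concurrent straight lines in some topological chart of $X$.
\end{itemize}
The components of the sets $P\cap Q$ are the \emph{double curves}, and the points on three sheets are the \emph{triple points}. An arrangement also includes a labelling:
\begin{itemize}
\item[(A3)] Each double curve of $P\cap Q$ is \emph{labelled}, equivariantly, by a line of $P^0\cap Q^0$. The labels of the three double curves through a triple point pass through a common vertex, called the label of the triple point.
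\end{itemize}
\end{definition}

By (F1), all the points where a given double curve meets a given third sheet have the same label.

We need the fragmentation lemma of Edwards and Kirby \cite{EK}, in the form stated in \cite[Lemma 9]{MR}.

\begin{lemma}\label{frag}
Let $B_1,\dots,B_r$ be an open cover of a compact manifold. Every homeomorphism close enough to the identity can be written $e_r\circ\dots\circ e_1$ with $e_j$ supported in $B_j$.
\end{lemma}

\begin{lemma}\label{existence}
If $\tf$ is slow, there exists an arrangement.
\end{lemma}

\begin{proof}
With the notation of Definition \ref{slow}, the formula $K_0(y,t)=(F_t(y),t)$, $0\leq t\leq1$, extends to an equivariant map $K_0:E\to E_A$. The functions $h_i\circ K_0$ increase strictly along verticals. The issue is to obtain general position although $f$ is not smooth.

Each vertical meets the preimage of the model sheets in a discrete set. So there are a minimal cover of $S$ by small open discs $B_1,\dots,B_r$ and times $0<t_1<\dots<t_r<1$ such that $K_0(\tilde B_j\times\{t_j\})$ stays at positive distance from the model sheets. Here $\tilde B_j$ is the preimage of $B_j$ in $X$.

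Approximate $f$ by a diffeomorphism $g$, and $F$ by a smooth equivariant map. The same formula gives a map $E_{\tilde g}\to E_A$. Smooth its corners at integer times, and perturb its first component to make it transverse to the lines and vertices. As $V$ is open and fibrewise convex, the velocities can be kept in $V$. We obtain a smooth equivariant map $K:E_{\tilde g}\to E_A$, close to $K_0$ on $X\times[0,1]$. The functions $h_i\circ K$ increase strictly along verticals, with positive derivative near the preimages of the lines. The sets $K(\tilde B_j\times\{t_j\})$ still miss the model sheets. The preimages of the model sheets form an arrangement in $E_{\tilde g}$, labelled by $K$.

We transfer it to $E$. Write $g^{-1}f=e_r\cdots e_1$ by Lemma \ref{frag}, and let $\tilde e_j$ be the lift of $e_j$ supported in $\tilde B_j$. Then $\tilde g^{-1}\tf=\tilde e_r\cdots\tilde e_1$, since both lifts move only slightly a point which lies in $\tilde B_r$ and in no other $\tilde B_j$. Put $t_0=0$, $t_{r+1}=1$, and
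$$J(y,t)=(\tilde e_j\cdots\tilde e_1(y),t)\quad\text{for }t_j\leq t<t_{j+1}.$$
This extends to an equivariant bijection $J:E\to E_{\tilde g}$, continuous at integer times. Its jumps take place inside components of the sets $\tilde B_j\times\{t_j\}$ and of their translates.

Along a vertical, $h_iKJ$ therefore increases strictly between jumps, and no jump reaches or crosses an integer. Between consecutive integer times it gains at least a fixed positive amount, because $KJ$ is close to $K_0$ at times $0$ and $1$. So it takes each integer value exactly once. Near any point where it does, $J$ is the product of a homeomorphism of $X$ with the identity. Hence the preimages of the model sheets under $KJ$ form an arrangement.
\end{proof}

The \emph{complexity} of an arrangement is the pair formed by the number of $G$-orbits of triple points and the number of $G$-orbits of double curves. Both are finite. \emph{From now on we fix an arrangement whose complexity is minimal for the lexicographic order.} We will show that it is a copy of the model. Every modification below is performed equivariantly.

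\subsection{Removing bounded regions}

For $q\in E$, let $a_i(q)$ be the index $a$ of the highest sheet of colour $i$ passing through or below $q$. We call $\ell=a_1+a_2+a_3$ the \emph{level}. A \emph{face} of a sheet $Q$ is a component of the complement in $Q$ of the other sheets. The level is constant on a face, and it changes by $\pm1$ across a double curve of $Q$. A face is \emph{high} if the level drops across every double curve in its boundary, and \emph{low} if it always rises.

\begin{lemma}\label{faces}
No relatively compact face is high or low.
\end{lemma}

\begin{proof}
\textbf{First step.} \emph{No face is a disc bounded by a double curve without triple points.}

Let $D\subset Q$ be such a face, bounded by $c\subset P\cap Q$. Let $\Omega$ be a closed disc slightly larger than $\pr(\overline D)$. On $\Omega\setminus\pr(\overline D)$ the function $\tau_P-\tau_Q$ is small and of constant sign. Redefine $\tau_P$ inside $\Omega$ so that this is true on all of $\Omega$.

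The translates of $\overline D$ are pairwise disjoint. The discs bounded in $P$ by $c$ and by its images under the stabiliser of $P$ are disjoint too: they cannot be nested, by Brouwer's theorem. So the modification can be done equivariantly. The new pieces meet no other sheet, and the order within each colour is unchanged. Some double curves, including $c$, disappear, and the others are unchanged. No triple point is created. This contradicts minimality.

\textbf{Second step.} \emph{A relatively compact face which is high or low has no triple point in its boundary.}

The two cases are exchanged by reversing the vertical direction, so let $D\subset Q$ be high. Let $P$ and $R$ be the highest sheets of the two other colours lying below $D$. Then $\partial D\subset P\cup R$. At a triple point of $\partial D$, one half of the curve $Z(P,R)$ enters $\pr(D)$. Follow it until it leaves $\pr(D)$. This gives an arc of $P\cap R$ with both ends on $Q$ and with interior below $D$.

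Let $Q'$ be the lowest sheet of the colour of $Q$ which meets this arc. There is a subarc $e$ with both ends on $Q'$ whose interior is below $Q'$ and contains no triple point. Both ends have the same label $v$. By the choice of $P$, $R$ and $Q'$, the vertical disc
$$W=\{(y,t):y\in\pr(e),\ \tau_P(y)\leq t\leq\tau_{Q'}(y)\}$$
meets no sheet other than these three.

If $\gamma\in G$ and $\gamma W$ meets $W$, then going down the vertical from a common point shows that $\gamma e$ meets $e$. These arcs then have a common end. So $\gamma v=v$, and $\gamma=1$. We may therefore modify the arrangement freely near $W$.

Choose a thin neighbourhood $U\cong[-2,2]\times[-1,1]$ of $\pr(e)=[-1,1]\times\{0\}$, with coordinates $(u,w)$. We can arrange that in $U$ the set $Z(P,R)$ is $\{w=0\}$, and $Z(P,Q')\cup Z(R,Q')$ consists of the four segments $u=\pm1\pm w/2$. Put $m=\min(\tau_P,\tau_R)$ and $M=\max(\tau_P,\tau_R)$. For small $\eta>0$, define $\varphi$ on $U$ by interpolating linearly in $|w|$ between the functions
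$$m-\eta,\quad m,\quad M,\quad\max(M,\tau_{Q'})+1\qquad\text{at}\qquad|w|=0,\ \tfrac14,\ \tfrac12,\ 1.$$
Replace $\tau_{Q'}$ by $\min(\tau_{Q'},\varphi)$ on $U$. Nothing changes on $\partial U$, and the change takes place near $W$.

The new sheet passes below $e$. The two arcs of $Z(P,Q')\cap U$ are reconnected along a band into two polygonal arcs, and the same goes for $Z(R,Q')$. The two old arcs of $P\cap Q'$ had the same label, namely the line of $P^0\cap Q'^0$ through $v$. We give this label to the new arcs, and proceed likewise for $R\cap Q'$. The result is an arrangement with two fewer orbits of triple points, a contradiction.

\textbf{Third step.} Suppose that a relatively compact face of $Q$ is high or low. By the second step, $Q$ contains a closed double curve without triple points. Take one, $c$, which is innermost in $Q$ among such curves. If the level rises when one crosses $c$ inwards, take a face of maximal level inside $c$; it is high. Otherwise take one of minimal level; it is low. By the second step, the boundary of this face consists of closed curves without triple points, so it is $c$. This contradicts the first step.
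\end{proof}

\begin{corollary}\label{nobounded}
No double curve is a circle. For sheets $P,Q,R$ of three different colours, the set $\{\tau_Q>\max(\tau_P,\tau_R)\}$ has no bounded component.
\end{corollary}

\begin{proof}
A circle would enclose a high or low face, as in the third step above. Among the faces of $Q$ over a bounded component, one of maximal level would be high.
\end{proof}

\subsection{Removing parallel curves}

Every double curve $c$ is now a properly embedded copy of $\R$. By local finiteness its stabiliser acts cocompactly on it, so has finite index in the stabiliser of its label. This has two consequences. First, the number $n(L)$ of double curves with a given label $L$ is finite. Second, the stabiliser of $c$ shifts the sheets of the third colour non-trivially. Hence $c$ goes from below to above each of these sheets, and meets it in a finite odd number of points.

\begin{lemma}\label{count}
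Let $v$ be a vertex, $L_1,L_2,L_3$ the lines through it, $n_i=n(L_i)$, and $\mu$ the number of triple points labelled $v$. Then all the $n_i$ are positive, at most one of them exceeds $1$, and $1\leq\mu\leq n_1+n_2+n_3-2$.
\end{lemma}

\begin{proof}
Every sheet $P$ contains a double curve. Indeed, by (F1) some element of $G$ fixes $P$ and shifts the sheets of another colour, and these cannot all lie on one side of $P$. If a line is a label, then so are the lines which meet it, by the remark above and (A3). By (F3), every line is a label.

Let $c_1,c_2$ be double curves labelled $L_1,L_2$. They lie in a common sheet $P$. The stabiliser of $P$ acts freely, properly and cocompactly on the planes $P$ and $P^0$, so there is an equivariant homeomorphism $P\to P^0$. By periodicity, the image of $c_i$ follows $L_i$ from end to end at bounded distance. By (F2), $c_1$ and $c_2$ cross an odd number of times, and all these crossings are labelled $v$. Since $c_1$ carries an odd number of triple points labelled $v$, the number $n_2$ is odd. By symmetry, all the $n_i$ are odd and $\mu\geq n_in_j$ for $i\neq j$.

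On each of the $n_1+n_2+n_3$ curves, keep the part lying on or above the third of the three sheets determined by $v$. The projections of these parts form a graph $Y\subset X$ with $\mu$ trivalent vertices and $n_1+n_2+n_3$ unbounded edges. On $Y$ the maximum of the three height functions is attained at least twice. A cycle of $Y$ would therefore enclose a bounded region of the kind excluded by Corollary \ref{nobounded}. So $Y$ is a forest. A trivalent tree with $m$ vertices has $m+2$ ends, whence $\mu\leq n_1+n_2+n_3-2$.

If $n_1\geq n_2\geq n_3$, we deduce $(n_1-1)(n_2-1)\leq n_3-1\leq n_2-1$. As $n_1$ is odd, this forces $n_2=1$.
\end{proof}

\begin{lemma}\label{single}
For every line $L$ we have $n(L)=1$.
\end{lemma}

\begin{proof}
Let $P,Q$ be sheets of different colours and $D$ a component of $\{\tau_P<\tau_Q\}$. We call
$$W=\{(y,t):y\in\overline D,\ \tau_P(y)\leq t\leq\tau_Q(y)\}$$
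a \emph{pocket} if it is invariant and cocompact under some $\gamma\neq1$ in $G$. After replacing $\gamma$ by a power, $P/\langle\gamma\rangle$ is an open annulus in which the double curves over $\partial D$ become disjoint essential circles. So $D$ is a strip bounded by two curves. Their labels are both translated by $\gamma$, hence equal by (F2). We call this line the label of the pocket; it satisfies $n\geq2$.

Conversely, two double curves with the same label bound a periodic strip in their sheet, and over this strip there is a pocket. So it suffices to show that pockets do not exist.

\textbf{First step: an innermost pocket.} Suppose that $W$ is a pocket. If another sheet $P'$ of the colour of $P$ meets $W$, then a component of $\{\tau_{P'}<\tau_Q\}$ lies in $D$. It is unbounded by Corollary \ref{nobounded}, hence periodic by local finiteness, and it gives a smaller pocket. The same holds for the colour of $Q$. The element $\gamma$ fixes all the sheets of these two colours, so only finitely many of them meet $W$. We may thus assume that only $P$ and $Q$ do. Let $L$ be the label of $W$. The triple points of $W$ then lie on its two boundary curves, so their labels lie on $L$.

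\textbf{Second step: its translates.} Let $W'\neq W$ be a translate which meets $W$, with label $L'$. One of the two colours of $\partial W'$ is the colour of $P$ or of $Q$, so $\partial W'$ is not contained in the interior of $W$. The same holds with the roles exchanged. Since the pockets and their boundaries are connected, $\partial W$ meets $\partial W'$.

Both boundaries are unions of closures of faces, and every double curve is cut by triple points into compact arcs. So $\partial W\cap\partial W'$ contains a triple point, and $L$ meets $L'$. By Lemma \ref{count}, $L=L'$. Thus $W$ and $W'$ lie between the same two sheets and are adjacent along a boundary curve.

\textbf{Third step: the exchange.} In every translate of $W$, exchange the top and the bottom between the two sheets concerned. The union of the sheets is unchanged. By the first step, (A1) still holds. Along a curve which bounds two of these pockets, the two sheets still cross as in (A2).

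Along a curve $c$ which bounds only one of them, the two sheets now touch without crossing. Such curves exist because $n(L)$ is finite, and they are pairwise disjoint by the second step. Separate the two sheets by pushing the lower one slightly down near $c$. At a point where $c$ meets a third sheet $R$, the set where the lower sheet is above $R$ is a sector. We choose the push so as to cut off the tip of this sector along an arc. Then (A2) holds. The triple points on $c$ have disappeared, and none has been created.

It remains to label the double curves. Let $R$ be a sheet of the third colour. Before the exchange, every component of $P\cap R\cap W$ or of $Q\cap R\cap W$ reached a boundary curve of $W$, because a double curve meets all the sheets of its third colour. Its label therefore passed through the vertex $L\cap R^0$. After the exchange, label each of these arcs by the line through this vertex which lies in the appropriate two model sheets. This agrees with the labels of the adjacent arcs, so (A3) holds. The complexity has decreased, a contradiction.
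\end{proof}

\subsection{Construction of the conjugacy}

Let $\Sigma\subset E$ and $\Sigma^0\subset E_A$ be the unions of the sheets and of the model sheets. The functions $a_i$ and $\ell$ are also defined in the model, where $a_i=\lfloor h_i\rfloor$.

\begin{lemma}\label{iso}
There is a $G$-equivariant homeomorphism $\Psi:\Sigma\to\Sigma^0$ which sends each sheet $P$ onto $P^0$ and preserves $a_1,a_2,a_3$.
\end{lemma}

\begin{proof}
By Lemmas \ref{count} and \ref{single}, labelling is a bijection from double curves to lines, and from triple points to vertices. Each double curve meets the sheets of the third colour once each, hence in the order of their indices. This defines $\Psi$ equivariantly on the union of the double curves, and there it preserves the $a_i$. In particular, the double curves of a sheet $P$ form a connected unbounded graph.

Let $C^0$ be the boundary of a face of $P^0$, and let $C=\Psi^{-1}(C^0)$, a Jordan curve in $P$. The two sides of an edge in a sheet are distinguished by whether this sheet lies above or below the other sheet through the edge. Mark on each edge of $C$ the side which corresponds to the model face. At each vertex of $C$, the two edges bound a quadrant on the marked side of both, as they do in the model. So all the marked sides face the same component of $P\setminus C$, and no edge leaves $C$ into this component. Since the graph is connected and unbounded, this component is the bounded one, and it is a face.

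Every side of every edge occurs in this way, so the faces correspond bijectively. The group $G$ permutes them freely, and we extend $\Psi$ over them by the Schoenflies theorem.
\end{proof}

\begin{proof}[Proof of Proposition \ref{key}]
For $j\in\Z$, put $\theta_j(y)=\min\{t:\ell(y,t)\geq j\}$. This is the minimum of $\max(\tau_P,\tau_Q,\tau_R)$ over the triples of sheets of distinct colours whose indices add up to $j$. Locally only finitely many triples matter, so $\theta_j$ is continuous. Let $T_j\subset\Sigma$ be its graph, and define $\theta^0_j$ and $T_j^0$ likewise in the model.

A point $q$ lying on exactly $\nu$ sheets belongs to $T_j$ if and only if $\ell(q)-\nu<j\leq\ell(q)$. Hence $\Psi(T_j)=T^0_j$, and
$$H_j(y)=\pr\,\Psi(y,\theta_j(y))$$
is a homeomorphism of $X$. Since $h_1+h_2+h_3=3kt$, the group $\Gamma$ preserves $\ell$ and $\zeta$ adds $3k$ to it. So $H_j$ commutes with $\Gamma$, and $(y,\theta_{3k}(y))=\zeta(\tf(y),\theta_0(\tf(y)))$. This gives $H_{3k}=A^{-1}H_0\tf$. We take $H=H_0$, so that $g=H_{3k}H_0^{-1}$.

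Let us prove the first estimate. The $a_i$ do not decrease along the verticals of $E$, and $\Psi$ preserves them. Therefore
$$h_i\Psi(y,\theta_{3k}(y))>h_i\Psi(y,\theta_0(y))-1.$$
On $T_j^0$ we have $j\leq3kt\leq j+2$, so the $t$-coordinates of these two points of $E_A$ differ by at most $1+2/(3k)$. Hence $x_i(H_{3k}(y))-x_i(H_0(y))\geq-1-2/k$.

For the second estimate, note that $H_{j+1}H_j^{-1}$ is the identity outside the open set $O=\{\theta_j^0<\theta^0_{j+1}\}$. Over a component of $O$, the open region between $T_j^0$ and $T^0_{j+1}$ is connected and misses $\Sigma^0$. By (F3), this component has $d_x$-diameter at most $C_1/k$. It is sent by $H_{j+1}H_j^{-1}$ onto a component with the same frontier. So this map moves points by at most $2C_1/k$. As $g$ is a composition of $3k$ such maps, we may take $C_0=6C_1$.
\end{proof}

\end{document}
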